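\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Number fields and their $K$--theory rings]{Divisible elements and the reconstruction of number fields from their $K$--theory rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a number field $F$ is determined, among all fields, by the graded ring $K_*(F)$ of its Quillen $K$--groups. The groups alone do not determine $F$. More generally, let $F$ and $F'$ be number fields and let $K_*(F)\to K_*(F')$ be a homomorphism of graded rings whose image contains the image of $K_*(\Q)$. We show that its component of degree one is, up to inversion, a field embedding $F\to F'$. In every other odd degree it is rationally a multiple of the map induced by that embedding. The main difficulty is to recognize the rational primes at which an element of $K_1(F)$ is a unit. We do this by testing which of its products with higher $K$--groups are divisible, along an $l$--adically convergent sequence of weights. All the results are unconditional.
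\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ring of integers $\OO_F$, and let
$$K_*(F):=\bigoplus_{i\ge 0}K_i(F)$$
be its Quillen $K$--theory. We regard $K_*(F)$ as an abstract graded ring, with product denoted by $\ast$. We are interested in whether this ring determines $F$.

The additive structure of $K$--theory is known to be too coarse for such a purpose. The first part of the following theorem was obtained by Komatsu in 1990 and the second by Komiya in 2026 (see \cite[\S1]{Ko} for both).

\begin{theorem}[Komatsu, Komiya]
If $F$ and $F'$ have the same zeta function, then for almost all primes $l$ the $l$--primary parts of $K_i(\OO_F)$ and $K_i(\OO_{F'})$ are isomorphic for every $i$. There are infinitely many pairs of non-isomorphic number fields with $K_i(\OO_F)\cong K_i(\OO_{F'})$ for every $i$.
\end{theorem}

\noindent In fact, the integrally equivalent fields of Prasad \cite{Pr} cannot be told apart by $K_*(F)$ even as a graded $K_*(\Q)$--module (see Remark \ref{module} below).

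The multiplicative structure has been studied mainly for Milnor's ring $K^M_*$. The guiding problem there is Question 1 of \cite{CP}.

\begin{question}[Cadoret--Pirutka]\label{question}
Is a field determined up to isomorphism by its Milnor $K$--ring?
\end{question}

\noindent In 2009, Bogomolov and Tschinkel \cite{BoT} answered this for function fields of dimension at least two over algebraically closed fields of characteristic zero. Their result was extended in \cite{CP} and \cite[Theorem 5.7]{To}.

\begin{theorem}[Bogomolov--Tschinkel, Cadoret--Pirutka, Topaz]
Within each of the following two classes, a field is determined by its Milnor $K$--ring.
\begin{enumerate}
\item Function fields of transcendence degree at least two over algebraically closed fields.
\item Finitely generated fields of transcendence degree at least two over their prime field.
\end{enumerate}
\end{theorem}

\noindent The proofs recover the relation of algebraic dependence from the ring, and then recover the addition from that relation. For a number field the relation is trivial, so this method gives no information.
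\medskip

In this paper we settle the counterpart of Question \ref{question} for the Quillen $K$--theory of number fields. Our result covers homomorphisms as well as isomorphisms.

\begin{definition}
Let $F$ and $F'$ be number fields. A homomorphism of graded rings $\varphi:K_*(F)\to K_*(F')$ is {\it admissible} if its image contains the image of $K_*(\Q)\to K_*(F')$.
\end{definition}

\noindent Every isomorphism is admissible, and so is every homomorphism of graded $K_*(\Q)$--algebras. Some such condition is needed in the theorem below, since the Adams operation $\psi^m$ is a ring endomorphism which acts on $K_1(F)=F^\times$ by $x\mapsto x^m$.

\begin{theorem}\label{main}
Let $F$ and $F'$ be number fields and let $\varphi:K_*(F)\to K_*(F')$ be admissible.
\begin{enumerate}
\item There are a unique field embedding $\sigma:F\to F'$ and a unique $\varepsilon\in\{\pm1\}$ such that
$$\varphi(x)=\sigma(x)^{\varepsilon}\qquad\text{for all }x\in F^\times.$$
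\item For every $n\ge2$ there is $a_n\in\Q$ such that $\varphi=a_n\sigma_*$ on $K_{2n-1}(F)\otimes\Q$.
\end{enumerate}
If $\varphi$ is an isomorphism, then so is $\sigma$, and one can take $a_n\in\{\pm1\}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $F$ be a number field.
\begin{enumerate}
\item If $F'$ is any field such that $K_*(F')\cong K_*(F)$ as graded rings, then $F'\cong F$.
\item The field $F$ embeds in a number field $F'$ if and only if there is a homomorphism of graded $K_*(\Q)$--algebras $K_*(F)\to K_*(F')$. The degree one components of such homomorphisms are exactly the field embeddings.
\end{enumerate}
\end{corollary}

\noindent This is an analogue of the Neukirch--Uchida theorem \cite[Ch.~XII]{NSW}, with $K_*(F)$ in place of the absolute Galois group.
\medskip

The valuations and boundary maps of $F$ are not part of the ring $K_*(F)$, and $\varphi$ is not assumed to respect them. The proof recovers enough of this local information in four steps.

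{\bf Step 1.} Let $l$ be an odd prime and let $q$ be a prime of odd order $j$ modulo $l$. For $n_k=jl^k$ we construct elements $y_k\in K_{2n_k-1}(\Z)$ whose reductions modulo $q$ have orders divisible by arbitrarily high powers of $l$ (Theorem \ref{reduction}). Modulo $l^k$, the weight $n_k$ can be exchanged for weight zero with a twist of finite order. There the assertion follows from Brumer's theorem on $l$--adic logarithms.

{\bf Step 2.} Suppose that $x\in F^\times$ is a unit above $q$. We choose $l$ so that the $l$--primary part of $x\ast K_{2n_k-1}(F)$ consists of divisible elements for all $k$. Divisibility is preserved by $\varphi$, and divisible elements have trivial boundary. Multiplying by the $y_k$, we find that $\varphi(x)$ is a unit above $q$ (Theorem \ref{units}).

{\bf Step 3.} By Step 2, the map $\varphi$ on $K_2$ preserves the kernel of the tame symbols above each $q\ge 5$. It follows that $\varphi$ respects power residue symbols up to scalars (Proposition \ref{residue}).

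{\bf Step 4.} Kummer theory turns these relations into an identity in a polynomial ring. Unique factorization then produces $\sigma$ (Theorem \ref{degreeone}). The higher odd degrees are treated in Theorem \ref{higher}.
\medskip

Several of the tools are known. The description of divisible elements in Lemma \ref{div} is a special case of results of Schneider \cite{Sch} and Banaszak \cite{Ba}. The exchange of weights modulo $l^k$ goes back to Soul\'e \cite{So}, and Banaszak and Popescu \cite{BP} combine it with the product formula for the boundary map in order to annihilate divisible elements. Our use of Brumer's theorem follows Greenberg \cite{Gre} and Gross \cite{Gro}. Step 4 belongs to the circle of ideas around the support problem \cite{CS}, \cite{BGK}, \cite{KP}. It is also related to Hoshi's criteria \cite{Ho} for a homomorphism of multiplicative groups to come from a field homomorphism, in which a correspondence between primes is part of the hypothesis.

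We end with two limitations. Step 2 uses $K$--groups of unbounded degree, so we make no claim about Question \ref{question} itself. The argument also uses tame symbols at infinitely many primes, and it does not apply to the graded ring $K_*(\OO_F)$.

\section{Basic facts about Frobenius elements}

The first two lemmas are applications of the Chebotarev density theorem.

\begin{lemma}\label{choice}
Let $q$ be a prime, let $\Sigma$ be a finite set of primes different from $q$, and let $d\ge1$. There are infinitely many odd primes $l\notin\Sigma\cup\{q\}$ such that the order $j$ of $q$ modulo $l$ is odd and
$$p^{fj}\not\equiv1 \pmod l\qquad\text{for all }p\in\Sigma\text{ and }1\le f\le d.$$
\end{lemma}

\begin{proof}
Fix a prime $t>\max(d,q)$, and put
$$M_1:=\Q(\sqrt{-1},\sqrt q),\qquad M_2:=\Q\bigl(\mu_{t^2},\,q^{1/t},\,p^{1/t}:p\in\Sigma\bigr).$$
Since $t$ is odd, a rational number which is a $t$--th power in an abelian extension of $\Q$ is a $t$--th power in $\Q$. Hence $\zeta_t$, $q$ and the $p\in\Sigma$ are independent in $\Q(\mu_t)^\times/t$. Thus there is $g_2\in G(M_2/\Q(\mu_t))$ which fixes $q^{1/t}$, moves $\zeta_{t^2}$, and moves each $p^{1/t}$. Let $g_1\in G(M_1/\Q)$ fix $\sqrt q$ and move $\sqrt{-1}$.

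The field $M_1\cap M_2$ has $2$--power degree, so it lies in $\Q(\mu_t)$. It is unramified at $t$, so it equals $\Q$. Therefore infinitely many primes $l$ have Frobenius conjugate to $(g_1,g_2)$ in $G(M_1M_2/\Q)$.

For such an $l$ outside $\Sigma\cup\{q\}$, each of $2$ and $t$ divides $l-1$ exactly once, and $q$ is a $2t$--th power modulo $l$. So $j$ is prime to $2t$. No $p\in\Sigma$ is a $t$--th power modulo $l$, so the order of $p$ is divisible by $t$. As $t\nmid fj$, the lemma follows.
\end{proof}

We write $\mu(L)$ for the group of roots of unity of a number field $L$.

\begin{lemma}\label{kummer}
Let $L/\Q$ be a finite Galois extension, let $S$ be a finite set of rational primes, and put $B:=\OO_L[1/S]^\times/\mu(L)$. Let $l$ be a prime not dividing $|\mu(L)|$, and let $\lambda\in\Hom(B,\F_l)$. Then there are a prime $q\ge5$ outside $S$ which splits completely in $L(\mu_l)$, a prime $\mathfrak Q$ of $L$ above $q$, and a surjective homomorphism $\theta:\F_q^\times\to\F_l$, such that
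$$\lambda(b)=\theta(b \bmod \mathfrak Q)\qquad\text{for all } b\in\OO_L[1/S]^\times.$$
\end{lemma}

\begin{proof}
The group $B/l$ embeds in $L^\times/l$. The latter embeds in $L(\mu_l)^\times/l$, because $[L(\mu_l):L]$ is prime to $l$. Fix an isomorphism $\mu_l\cong\F_l$. Kummer theory identifies $\Hom(B,\F_l)$ with the Galois group of $L(\mu_l,B^{1/l})/L(\mu_l)$.

Infinitely many unramified primes of $L(\mu_l)$ of absolute degree one have Frobenius $\lambda$ in this extension. Choose one which lies over a prime $q\ge5$ outside $S$. Since $L(\mu_l)/\Q$ is Galois, $q$ splits completely. Take $\mathfrak Q$ below the chosen prime, and let $\theta$ be the $l$--th power residue symbol at the chosen prime.
\end{proof}

Now let $l$ be an odd prime, let $E:=\Q(\mu_l)$ and $\Delta:=G(E/\Q)$, and let $\omega:\Delta\to\Z_l^\times$ be the Teichm\"uller character. Put
$$e_j:=\frac1{l-1}\sum_{\delta\in\Delta}\omega^{-j}(\delta)\,\delta\in\Z_l[\Delta].$$
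Let $\X$ be the Galois group of the maximal abelian pro--$l$ extension of $E$ unramified outside $l$. It is a finitely generated $\Z_l$--module with an action of $\Delta$.

We will use Brumer's theorem \cite{Br} in the following form. If algebraic numbers in $\overline\Q_l$ are $l$--adic units and are multiplicatively independent, then their $l$--adic logarithms are linearly independent over the algebraic closure of $\Q$ in $\overline\Q_l$.

\begin{lemma}\label{brumer}
Let $j$ be an odd positive integer and let $q$ be a prime with $q^j\equiv1\pmod l$. Let $\mathrm{Fr}_{\mathfrak q}\in\X$ be the Frobenius of a prime $\mathfrak q$ of $E$ above $q$. Then $e_j\mathrm{Fr}_{\mathfrak q}$ generates a $\Z_l$--submodule of finite index in $e_j\X$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the group of principal units of $\Q_l(\mu_l)$. The reciprocity map $\mathcal U\to\X$ has finite cokernel. Its kernel is the closure of the group of global units lying in $\mathcal U$. Complex conjugation $c\in\Delta$ acts trivially on the global units modulo torsion, and $j$ is odd. Using the logarithm, we obtain
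\begin{equation}\label{rankone}
e_j\X\otimes_{\Z_l}\Q_l\;\cong\; e_j\,\mathcal U\otimes_{\Z_l}\Q_l\;\cong\; e_j\Q_l(\mu_l).
\end{equation}
This space has dimension one over $\Q_l$. So it suffices to show that $e_j\mathrm{Fr}_{\mathfrak q}$ has nonzero image in it.

Let $D\subset\Delta$ be the decomposition group of $q$. Its order divides $j$. Hence $\omega^j$ is trivial on $D$, and $c\notin D$. The ideal $\mathfrak q$ is extended from $E^D$. Thus $\mathfrak q^h=\alpha\OO_E$ for some $h\ge1$ and $\alpha\in E^D$. After raising to the power $l-1$ we may assume that $\alpha\in\mathcal U$. By Artin reciprocity, the image of $h\,e_j\mathrm{Fr}_{\mathfrak q}$ under \eqref{rankone} is, up to sign,
$$e_j\log_l\alpha=\frac{|D|}{l-1}\sum_{\delta}\omega^{-j}(\delta)\,\log_l\frac{\delta\alpha}{\delta c\alpha}.$$
Here $\delta$ runs over representatives of $\Delta/\langle D,c\rangle$.

The divisors $h(\delta\mathfrak q-\delta c\mathfrak q)$ of the numbers $\delta\alpha/\delta c\alpha$ are nonzero and have disjoint supports. So these numbers are multiplicatively independent. The coefficients $\omega^{-j}(\delta)$ are roots of unity. By Brumer's theorem the sum is not zero.
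\end{proof}

\section{Basic facts about the $K$--theory of number fields}

We write $K$--groups additively, except for $K_1$. If $A$ is a torsion abelian group and $z\in A$, then $A_l$ and $z_l$ denote the $l$--primary components. We put $\dv A:=\bigcap_{m\ge1}mA$. Every homomorphism of torsion groups commutes with $z\mapsto z_l$ and carries divisible elements to divisible elements. The facts recalled in \S\S3.1--3.2 can be found in \cite[Ch.~IV--VI]{We} and \cite{DF}.

\subsection{The localization sequence and products}
By Quillen, $K_{2n-1}(\F_q)$ is cyclic of order $q^n-1$ for every prime power $q$ and every $n\ge1$. An inclusion of finite fields induces an injection on $K_{2n-1}$.

Let $F$ be a number field with $r_1$ real and $r_2$ complex places. For a finite prime $v$ of $F$, let $k_v$ be the residue field and $Nv:=|k_v|$. We also write $v$ for the normalized valuation. For $n\ge1$ there is an exact sequence
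\begin{equation}\label{loc}
0\longrightarrow K_{2n}(\OO_F)\longrightarrow K_{2n}(F)\xrightarrow{\ \oplus\,\partial_v\ }\bigoplus_vK_{2n-1}(k_v)\longrightarrow0 .
\end{equation}
The group $K_{2n}(\OO_F)$ is finite, so $K_{2n}(F)$ is torsion. For $n\ge2$, the group $K_{2n-1}(F)=K_{2n-1}(\OO_F)$ is finitely generated. By Borel, its rank is $r_1+r_2$ for $n$ odd and $r_2$ for $n$ even.

For $n\ge2$ let $\rho_v:K_{2n-1}(F)\to K_{2n-1}(k_v)$ be the reduction map. For a $v$--adic unit $u\in F^\times$ put $\rho_v(u):=u\bmod v$. The map $\partial_v$ is linear over the $K$--theory of the local ring at $v$. With a suitable choice of its sign, this gives
\begin{equation}\label{product}
\partial_v(x\ast y)=v(x)\cdot\rho_v(y)\qquad\text{for }x\in F^\times.
\end{equation}
Here $y$ is either an element of $K_{2n-1}(F)$ with $n\ge2$, or a $v$--adic unit. In the second case the right side means $\rho_v(y)^{v(x)}$.

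\subsection{\'Etale cohomology}
Let $l$ be an odd prime. Let $R$ be $F$, $\OO_F[1/l]$, or $k_v$ with $v\nmid l$. For $n\ge2$ there are maps
$$c_k:K_{2n-1}(R)\longrightarrow H^1(R,\Z/l^k(n)),$$
natural in $R$ and compatible as $k$ varies. We use two consequences of the Quillen--Lichtenbaum conjecture, which is a theorem by the work of Rost and Voevodsky.

First, if $R$ is $\OO_F[1/l]$ or $k_v$, then the $c_k$ induce $K_{2n-1}(R)\otimes\Z_l\cong H^1(R,\Z_l(n))$. In particular, $c_1$ gives an injection
\begin{equation}\label{odd}
K_{2n-1}(R)/l\hookrightarrow H^1(R,\Z/l(n)).
\end{equation}
Note that $K_{2n-1}(\OO_F[1/l])=K_{2n-1}(F)$.

Second, let $R$ be $F$ or $\OO_F[1/l]$, let $n\ge1$, and assume that $H^0(R,\Z/l(n))=0$. Then there is an injection, natural in $R$,
\begin{equation}\label{even}
K_{2n}(R)/l^k\hookrightarrow K_{2n}(R;\Z/l^k)\cong H^2(R,\Z/l^k(n+1)).
\end{equation}

\subsection{Divisible elements}
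The next lemma describes the kernel of the boundary map in purely group theoretic terms. It is contained in \cite{Sch} and \cite{Ba}, given the Quillen--Lichtenbaum conjecture (see also \cite[\S1]{BP}). We include a proof.

\begin{lemma}\label{div}
Let $n\ge1$ and let $l$ be a prime.
\begin{enumerate}
\item Every $\partial_v$ vanishes on $\dv K_{2n}(F)_l$.
\item If $l$ is odd and unramified in $F$, and $(l-1)\nmid n$, then
$$\dv K_{2n}(F)_l=K_{2n}(\OO_F)_l .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $K_{2n-1}(k_v)$ is finite. By \eqref{loc} it gives one inclusion in (2).

Under the hypotheses of (2), we have $[F_v(\mu_l):F_v]=l-1$ for all $v\mid l$. Hence $H^0(F_v,\Z/l^k(\pm n))=0$ for such $v$, and \eqref{even} applies. Put $M:=\Z/l^k(n+1)$. It suffices to show that the map $H^2(\OO_F[1/l],M)\to H^2(F,M)$ is zero for every $k$.

A class in its image is trivial at every place. At a finite $v\nmid l$, it comes from $H^2(k_v,M)=0$. At $v\mid l$, the group $H^2(F_v,M)$ is dual to $H^0(F_v,\Z/l^k(-n))=0$. At an infinite place the local group vanishes since $l$ is odd.

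By Poitou--Tate duality \cite[Ch.~VIII, \S6]{NSW}, the group of locally trivial classes in $H^2(F,M)$ is dual to the group of locally trivial classes in $H^1(F,\Z/l^k(-n))$. By the Chebotarev theorem, a class of the second kind is inflated from $G(F(\mu_{l^k})/F)$. This group is cyclic, so it is a decomposition group, and the class is zero.
\end{proof}

\subsection{Symbols of units}
For a rational prime $q$, put
$$U_q(F):=\{x\in F^\times:\ v(x)=0\text{ for all }v\mid q\}.$$
Let $S_q(F)\subset K_2(F)$ be the subgroup generated by the products $u\ast u'$ with $u,u'\in U_q(F)$. Recall that $K_2(F)$ is generated by the products $x\ast y$ with $x,y\in F^\times$. These satisfy
$$x\ast(1-x)=0,\qquad x\ast x=x\ast(-1),\qquad x\ast y=-\,y\ast x .$$
The following fact is classical.

\begin{lemma}\label{symbols}
If $q\ge5$, then $S_q(F)$ is the kernel of the surjection
$$\bigoplus_{v\mid q}\partial_v:K_2(F)\longrightarrow\bigoplus_{v\mid q}k_v^\times .$$
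\end{lemma}

\begin{proof}
By \eqref{product}, $S_q(F)$ lies in the kernel. In the rest of the proof $v$ and $w$ denote primes above $q$. Choose $\pi_v\in\OO_F$ with $v(\pi_v)=1$ and $\pi_v\equiv1\pmod w$ for all $w\ne v$. These elements and $U_q(F)$ generate $F^\times$.

For $v\ne w$, the sum $s:=\pi_v+\pi_w$ lies in $U_q(F)$, and $(\pi_v/s)\ast(\pi_w/s)=0$. Also $\pi_v\ast\pi_v=\pi_v\ast(-1)$. Hence every $z\in K_2(F)$ is congruent modulo $S_q(F)$ to a sum $\sum_v\pi_v\ast u_v$ with $u_v\in U_q(F)$. We then have $\partial_v(z)=\rho_v(u_v)$. It remains to show that $\pi_v\ast u\in S_q(F)$ whenever $u\in U_q(F)$ and $u\equiv1\pmod v$.

If $(1-u)/\pi_v\in U_q(F)$, this follows from $(1-u)\ast u=0$. In general, since the residue fields have at least five elements, we can choose $u_1\in U_q(F)$ with
$$u_1\equiv1\pmod v,\qquad u_1\not\equiv1,u\pmod{v^2},\qquad u_1\not\equiv1,u\pmod w\quad(w\ne v).$$
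The case already treated applies to both $u_1$ and $u/u_1$.
\end{proof}

\section{Construction of the elements $y_k$ and first applications}

\subsection{Constructing elements with reductions of large order}
Fix an odd prime $l$, a prime $q$, and an odd positive integer $j$ with $q^j\equiv1\pmod l$.

\begin{definition}\label{yk}
For $k\ge1$ put $n_k:=jl^k$, and choose an element
$$y_k\in K_{2n_k-1}(\Z),\qquad y_k\notin l\,K_{2n_k-1}(\Z).$$
\end{definition}

\noindent Such an element exists: $n_k$ is odd and at least $3$, so the group is finitely generated of rank one.

\begin{theorem}\label{reduction}
There is an integer $b\ge0$, independent of $k$, such that the order of $\rho_q(y_k)\in K_{2n_k-1}(\F_q)$ is divisible by $l^{k-b}$ for all $k>b$.
\end{theorem}

\begin{proof}
We use the notation of Lemma \ref{brumer}. Let $l^b$ be the index of $\Z_l\,e_j\mathrm{Fr}_{\mathfrak q}$ in $e_j\X$.

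The $n_k$--th power of the $l$--adic cyclotomic character is congruent to $\omega^j$ modulo $l^k$. So the absolute Galois group of $E$ acts trivially on $\Z/l^k(n_k)$, and $\Delta$ acts through $\omega^j$. Since $|\Delta|$ is prime to $l$, restriction to $E$ gives
\begin{equation}\label{twist}
H^1(\Z[1/l],\Z/l^k(n_k))\cong\Hom_\Delta(\X,\Z/l^k(n_k))=\Hom(e_j\X,\Z/l^k(n_k)).
\end{equation}
The same holds with $\Z/l(n_k)$ in place of $\Z/l^k(n_k)$.

Let $\psi_k$ be the homomorphism which corresponds to $c_k(y_k)$ under \eqref{twist}. Its reduction modulo $l$ corresponds to $c_1(y_k)$, which is nonzero by \eqref{odd}. Hence $\psi_k$ is surjective. It follows that $\psi_k(\mathrm{Fr}_{\mathfrak q})=\psi_k(e_j\mathrm{Fr}_{\mathfrak q})$ generates a subgroup of index at most $l^b$ in $\Z/l^k(n_k)$.

By naturality of $c_k$, the element $\psi_k(\mathrm{Fr}_{\mathfrak q})$ is the image of $\rho_q(y_k)$ under the homomorphism
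$$K_{2n_k-1}(\F_q)\longrightarrow K_{2n_k-1}(k_{\mathfrak q})\xrightarrow{\ c_k\ }H^1(k_{\mathfrak q},\Z/l^k(n_k))\cong\Z/l^k(n_k),$$
where the last map is evaluation at the Frobenius. This proves the theorem.
\end{proof}

\subsection{Recognizing the units above a rational prime}
From here through \S5.3, $F$ and $F'$ are number fields, $d:=[F:\Q]$, and $\varphi:K_*(F)\to K_*(F')$ is an admissible homomorphism.

\begin{theorem}\label{units}
For every rational prime $q$ we have $\varphi(U_q(F))\subset U_q(F')$.
\end{theorem}

\begin{proof}
Let $x\in U_q(F)$. Let $\Sigma$ be the finite set of rational primes below the $v$ with $v(x)\ne0$. Then $q\notin\Sigma$. Choose $l$ and $j$ as in Lemma \ref{choice}, with $l$ unramified in $F$. Let $n_k$ and $y_k$ be as in Definition \ref{yk}.

Suppose that $v(x)\ne0$. Then $Nv=p^f$ with $p\in\Sigma$ and $f\le d$, so
$$Nv^{\,n_k}\equiv p^{fj}\not\equiv1\pmod l .$$
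Thus $K_{2n_k-1}(k_v)_l=0$. By \eqref{loc} and \eqref{product}, the element $(x\ast y)_l$ lies in $K_{2n_k}(\OO_F)_l$ for every $y\in K_{2n_k-1}(F)$. Since $n_k$ is odd, it is not divisible by $l-1$. Lemma \ref{div}(2) shows that $(x\ast y)_l$ is a divisible element. Applying $\varphi$, we obtain
\begin{equation}\label{divprod}
(\varphi(x)\ast\varphi(y))_l\in\dv K_{2n_k}(F')_l\qquad\text{for all }y\in K_{2n_k-1}(F).
\end{equation}

Let $y_k'$ be the image of $y_k$ in $K_{2n_k-1}(F')$. As $\varphi$ is admissible, we may take $\varphi(y)=y_k'$ in \eqref{divprod}. Let $v'$ be a prime of $F'$ above $q$. Lemma \ref{div}(1) and \eqref{product} give
$$v'(\varphi(x))\cdot\rho_{v'}(y_k')_l=0 .$$
The element $\rho_{v'}(y_k')$ is the image of $\rho_q(y_k)$ under the injection $K_{2n_k-1}(\F_q)\to K_{2n_k-1}(k_{v'})$. By Theorem \ref{reduction}, the integer $v'(\varphi(x))$ is divisible by $l^{k-b}$ for all $k>b$. Hence it is zero.
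\end{proof}

\begin{corollary}\label{kernel}
Let $q\ge5$ be a prime and let $z\in K_2(F)$. If $\partial_v(z)$ is trivial for all primes $v\mid q$ of $F$, then $\partial_{v'}(\varphi(z))$ is trivial for all primes $v'\mid q$ of $F'$.
\end{corollary}

\begin{proof}
Theorem \ref{units} gives $\varphi(S_q(F))\subset S_q(F')$. Now apply Lemma \ref{symbols}.
\end{proof}

\section{Constructing field embeddings out of admissible homomorphisms}

\subsection{Power residue symbols}

\begin{proposition}\label{residue}
Let $q\ge5$ be a prime which splits completely in $F$ and in $F'$. Let $l$ be a prime and let $\theta:\F_q^\times\to\F_l$ be a surjective homomorphism. For every prime $v'\mid q$ of $F'$ there are a prime $v\mid q$ of $F$ and an element $\gamma\in\F_l$ such that
$$\theta(\rho_{v'}(\varphi(u)))=\gamma\cdot\theta(\rho_v(u))\qquad\text{for all }u\in U_q(F).$$
\end{proposition}

\begin{proof}
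The left side is defined by Theorem \ref{units}. By Corollary \ref{kernel}, the map $\theta\circ\partial_{v'}\circ\varphi$ on $K_2(F)$ factors through $\bigoplus_{w\mid q}k_w^\times$. Hence it equals $\sum_{w\mid q}\gamma_w\,\theta\circ\partial_w$ for some $\gamma_w\in\F_l$. Evaluating at $x\ast u$ and using \eqref{product}, we get
\begin{equation}\label{bilinear}
v'(\varphi(x))\cdot\theta(\rho_{v'}(\varphi(u)))=\sum_{w\mid q}\gamma_w\,w(x)\,\theta(\rho_w(u))
\end{equation}
for all $x\in F^\times$ and $u\in U_q(F)$.

The homomorphism $v'\circ\varphi:F^\times\to\Z$ is surjective, because $q\in\varphi(F^\times)$ and $v'(q)=1$. It vanishes on $U_q(F)$. Let the $\pi_v$ be as in the proof of Lemma \ref{symbols}. Then $v'(\varphi(\pi_v))$ is prime to $l$ for some $v\mid q$. Take $x=\pi_v$ in \eqref{bilinear}.
\end{proof}

\subsection{The component of degree one}
Let $L/\Q$ be a finite Galois extension containing $F'$ and a copy of $F$. Let $T$ be the set of the $d$ embeddings $F\to L$. Put $V:=L^\times\otimes\Q$, and write $[z]\in V$ for the class of $z\in L^\times$. The symmetric algebra $\Sym(V)$ is a polynomial ring over $\Q$, hence a unique factorization domain. For $\tau\in T$ and $x,y\in F^\times$, define
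$$D_\tau(x,y):=[\varphi(x)]\,[\tau(y)]-[\varphi(y)]\,[\tau(x)]\in\Sym^2(V).$$

\begin{lemma}\label{proportional}
There are $\sigma\in T$ and $a\in\Q$ such that $[\varphi(x)]=a[\sigma(x)]$ for all $x\in F^\times$.
\end{lemma}

\begin{proof}
We first show that $D_\sigma$ vanishes identically for some $\sigma\in T$. Assume the contrary. For each $\tau\in T$ choose $x_\tau,y_\tau\in F^\times$ with $D_\tau(x_\tau,y_\tau)\ne0$. Then
$$P:=\prod_{\tau\in T}D_\tau(x_\tau,y_\tau)\ne0 .$$
Choose a finite set $S$ of rational primes such that all the $x_\tau$, $y_\tau$, $\varphi(x_\tau)$, $\varphi(y_\tau)$ are units outside $S$. Let $B\subset V$ be the lattice of Lemma \ref{kummer}. Then $P$ is a nonzero element of $\Sym^{2d}_{\Z}(B)$, that is, a nonzero integral polynomial of degree $2d$ in a basis of $B$.

Let $l>2d$ be a prime which does not divide $|\mu(L)|$ and modulo which $P$ is nonzero. A nonzero polynomial over $\F_l$ of degree less than $l$ takes a nonzero value. So there is $\lambda\in\Hom(B,\F_l)$ with $P(\lambda)\ne0$.

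Choose $q$, $\mathfrak Q$ and $\theta$ for this $\lambda$ by Lemma \ref{kummer}. Apply Proposition \ref{residue} to the prime $v'$ of $F'$ below $\mathfrak Q$, and let $v$ and $\gamma$ be the result. Since $L/\Q$ is Galois, $v=\tau^{-1}(\mathfrak Q)$ for some $\tau\in T$. All the residue fields involved are $\F_q$, and $x_\tau,y_\tau\in U_q(F)$. Therefore
$$\lambda(\varphi(x_\tau))=\gamma\,\lambda(\tau(x_\tau)),\qquad\lambda(\varphi(y_\tau))=\gamma\,\lambda(\tau(y_\tau)).$$
So the factor $D_\tau(x_\tau,y_\tau)$ of $P$ vanishes at $\lambda$, which is a contradiction.

Now let $\sigma$ be such that $D_\sigma=0$. Then $[\varphi(2)][3]=[\varphi(3)][2]$. The elements $[2]$ and $[3]$ of $V$ are linearly independent, so unique factorization gives $[\varphi(2)]=a[2]$ for some $a\in\Q$. For arbitrary $x$, the equality $D_\sigma(x,2)=0$ reads $[\varphi(x)][2]=a[2][\sigma(x)]$. We conclude by cancelling $[2]$.
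\end{proof}

\begin{theorem}\label{degreeone}
There are a unique field embedding $\sigma:F\to F'$ and a unique $\varepsilon\in\{\pm1\}$ such that $\varphi(x)=\sigma(x)^\varepsilon$ for all $x\in F^\times$.
\end{theorem}

\begin{proof}
The value $\varphi(2)$ determines $\varepsilon$, and then $\varphi$ determines $\sigma$. For the existence, take $\sigma$ and $a$ from Lemma \ref{proportional}. We have $a\ne0$, since $\varphi(F^\times)\supset\Q^\times$.

We first check that $\sigma(F)\subset F'$. Let $g\in G(L/F')$. Then $g$ fixes $[\sigma(x)]=a^{-1}[\varphi(x)]$ for all $x\in F^\times$. Hence $\sigma(F)$ is the union of the finitely many $\Q$--subspaces
$$\{z\in\sigma(F):\ gz=\zeta z\},\qquad\zeta\in\mu(L).$$
It must equal one of them, and then $\zeta=1$ because $g$ fixes $1$. So $g$ fixes $\sigma(F)$ pointwise, as required.

Next, let $q\ge5$ be a prime unramified in $F'$, and let $v'$ be a prime of $F'$ above it. Choose $x_0\in F^\times$ with $\varphi(x_0)=q$. We have $v'(\varphi(x))=a\,v'(\sigma(x))$ for all $x\in F^\times$. Taking $x=q$ shows that $a\in\Z$. Taking $x=x_0$ shows that $a$ divides $1$. Put $\varepsilon:=a$. Then
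$$\eta(x):=\varphi(x)\,\sigma(x)^{-\varepsilon}$$
defines a homomorphism $\eta:F^\times\to\mu(F')$.

It remains to prove that $\eta=1$. Let $U_q^1$ be the group of $x\in U_q(F)$ with $\rho_v(x)=1$ for all $v\mid q$. If $x\in U^1_q$, then $\partial_v(x_0\ast x)$ is trivial for all $v\mid q$. By Corollary \ref{kernel},
$$\rho_{v'}(\varphi(x))=\partial_{v'}(q\ast\varphi(x))=1 .$$
We also have $\rho_{v'}(\sigma(x))=1$, so $\rho_{v'}(\eta(x))=1$. The order of $\mu(F')$ is prime to $q$, since $q$ is odd and unramified in $F'$. Hence $\eta(x)=1$.

Finally, let $q_1,q_2\ge5$ be distinct primes unramified in $F'$. Weak approximation gives $F^\times=U^1_{q_1}U^1_{q_2}$. Thus $\eta=1$.
\end{proof}

\subsection{The components of higher odd degree}
Let $\sigma$ and $\varepsilon$ be as in Theorem \ref{degreeone}. The second half of the next proof is the usual argument for the support problem (cf.~\cite{BGK}).

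\begin{theorem}\label{higher}
For every $n\ge2$ there is $a_n\in\Q$ such that $\varphi=a_n\sigma_*$ on $K_{2n-1}(F)\otimes\Q$.
\end{theorem}

\begin{proof}
The transfer shows that $\sigma_*$ is injective on $K_{2n-1}(F)\otimes\Q$. By linear algebra, it suffices to prove that $z_1:=\sigma_*(y)$ and $z_2:=\varphi(y)$ are linearly dependent over $\Q$ for each $y\in K_{2n-1}(F)$. Assume that they are independent.

Let $h$ be the class number of $F$. Choose a prime $l>n+1$ which is unramified in $F'$ and prime to $h$, and such that $z_1,z_2$ are independent in $K_{2n-1}(F')/l$. We claim that for every prime $v'$ of $F'$ which is unramified over $\Q$,
\begin{equation}\label{support}
\rho_{v'}(z_1)_l=0\quad\Longrightarrow\quad\rho_{v'}(z_2)_l=0 .
\end{equation}
Indeed, put $v:=\sigma^{-1}(v')$ and let $x$ generate the ideal $v^h$. If $\rho_{v'}(z_1)_l=0$, then $\rho_v(y)_l=0$. By \eqref{product} and Lemma \ref{div}(2), the element $(x\ast y)_l$ is divisible. So is its image $(\sigma(x)^\varepsilon\ast z_2)_l$ under $\varphi$. Taking the boundary at $v'$ gives $\varepsilon h\,\rho_{v'}(z_2)_l=0$, which proves \eqref{support}.

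Put $F_1:=F'(\mu_l)$ and $F_2:=F'(\mu_{l^2})$. Restricting $c_1(z_1)$ and $c_1(z_2)$ to the absolute Galois group of $F_1$, we obtain homomorphisms $\psi_1,\psi_2:G_{F_1}\to\Z/l(n)$. The subgroup of order $l-1$ in $G(F_2/F')=(\Z/l^2)^\times$ acts nontrivially on $\Z/l(n)$. Hence $H^1(G(F_2/F'),\Z/l(n))=0$. By \eqref{odd} and inflation--restriction, $\psi_1$ and $\psi_2$ are linearly independent on $G_{F_2}$.

It follows that $(\psi_1,\psi_2)$ maps every coset of $G_{F_2}$ in $G_{F_1}$ onto $\Z/l(n)^{\oplus2}$. So there is $g\in G_{F_1}\setminus G_{F_2}$ with $\psi_1(g)=0$ and $\psi_2(g)\ne0$. Consider the finite abelian extension of $F_1$ generated by $F_2$ and the fields cut out by $\psi_1$ and $\psi_2$. Choose a prime of $F_1$, unramified and of degree one over $\Q$, whose Frobenius in this extension is $g$. Let $v'$ be the prime of $F'$ below it.

Then $l$ divides $Nv'-1$ exactly once. Since $l\nmid n$, the group $K_{2n-1}(k_{v'})_l$ has order $l$. By \eqref{odd} it embeds in $H^1(k_{v'},\Z/l(n))\cong\Z/l(n)$, and $\rho_{v'}(z_i)_l$ is sent to $\psi_i(g)$. This contradicts \eqref{support}.
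\end{proof}

\subsection{Reconstructing the field}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) are Theorems \ref{degreeone} and \ref{higher}. Suppose that $\varphi$ is an isomorphism. Then $\sigma$ is surjective by (1). Thus $\sigma_*^{-1}\varphi$ is an automorphism of the lattice $K_{2n-1}(F)/\mathrm{torsion}$, given by multiplication by $a_n$. Hence $a_n=\pm1$ if this lattice is nonzero. If it is zero, we take $a_n=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), it suffices by Theorem \ref{main} to show that $F'$ is a number field. The group $K_2(F')$ is torsion, and $K_5(F')$ has finite positive rank.

The group $K_2$ of a field is not torsion if the field is transcendental over $\Q$, or has transcendence degree at least two over $\F_p$ (see \cite[Ch.~I, \S5]{BaT}). So $F'$ is a directed union of finite fields, of global function fields, or of number fields. In the first two cases $K_5(F')$ would be torsion, by the theorems of Quillen and Harder \cite[Ch.~VI, \S6]{We}. Hence $F'$ is algebraic over $\Q$.

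For every number field $F_0\subset F'$, the transfer shows that $K_5(F_0)\otimes\Q$ embeds in $K_5(F')\otimes\Q$. The first space has dimension at least $[F_0:\Q]/2$. So these degrees are bounded, and $F'$ is a number field.

For (2), an embedding $F\to F'$ induces a homomorphism of graded $K_*(\Q)$--algebras. Conversely, such a homomorphism $\varphi$ is admissible and satisfies $\varphi(2)=2$. Thus Theorem \ref{main} applies with $\varepsilon=1$.
\end{proof}

\begin{remark}\label{module}
Corollary \ref{cor} fails for $K_*(\Q)$--modules. Let $L/\Q$ be a finite Galois extension with group $G$. The assignment $H\mapsto K_*(L^H)$ is a Mackey functor with values in graded $K_*(\Q)$--modules, in which restriction followed by transfer is multiplication by the index. By Yoshida's theorem \cite{Yo}, such a functor comes from an additive functor on permutation $\Z[G]$--modules. So $K_*(L^H)$ depends, as a graded $K_*(\Q)$--module, only on the $\Z[G]$--module $\Z[G/H]$. Scott found non-conjugate subgroups $H,H'$ of $G=PSL_2(\F_{29})$ with $\Z[G/H]\cong\Z[G/H']$, and this $G$ is a Galois group over $\Q$ (see \cite{Pr}). The fields $L^H$ and $L^{H'}$ are not isomorphic. Their $K$--theories are therefore isomorphic as graded $K_*(\Q)$--modules, but not as graded rings.
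\end{remark}

\begin{thebibliography}{NSW}

\bibitem[Ba]{Ba} G.~Banaszak, {\it Generalization of the Moore exact sequence and the wild kernel for higher $K$--groups}, Compositio Math. {\bf 86} (1993).

\bibitem[BGK]{BGK} G.~Banaszak, W.~Gajda, P.~Kraso\'n, {\it Support problem for the intermediate Jacobians of $l$--adic representations}, J. Number Theory {\bf 100} (2003), 133--168.

\bibitem[BP]{BP} G.~Banaszak, C.~D.~Popescu, {\it The Stickelberger splitting map and Euler systems in the $K$--theory of number fields}, J. Number Theory {\bf 133} (2013).

\bibitem[BaT]{BaT} H.~Bass, J.~Tate, {\it The Milnor ring of a global field}, in: Algebraic $K$--theory II, Lecture Notes in Math. {\bf 342}, Springer, 1973, 349--446.

\bibitem[BoT]{BoT} F.~Bogomolov, Yu.~Tschinkel, {\it Milnor $K_2$ and field homomorphisms}, arXiv:0902.4875.

\bibitem[Br]{Br} A.~Brumer, {\it On the units of algebraic number fields}, Mathematika {\bf 14} (1967), 121--124.

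\bibitem[CP]{CP} A.~Cadoret, A.~Pirutka, {\it Reconstructing function fields from Milnor $K$--theory}, arXiv:1808.04944.

\bibitem[CS]{CS} C.~Corrales-Rodrig\'a\~nez, R.~Schoof, {\it The support problem and its elliptic analogue}, J. Number Theory {\bf 64} (1997), 276--290.

\bibitem[DF]{DF} W.~Dwyer, E.~Friedlander, {\it Algebraic and \'etale $K$--theory}, Trans. Amer. Math. Soc. {\bf 292} (1985), 247--280.

\bibitem[Gre]{Gre} R.~Greenberg, {\it On a certain $l$--adic representation}, Invent. Math. {\bf 21} (1973), 117--124.

\bibitem[Gro]{Gro} B.~Gross, {\it $p$--adic $L$--series at $s=0$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 28} (1981), 979--994.

\bibitem[Ho]{Ho} Y.~Hoshi, {\it On the field-theoreticity of homomorphisms between the multiplicative groups of number fields}, Publ. Res. Inst. Math. Sci. {\bf 50} (2014).

\bibitem[KP]{KP} C.~Khare, D.~Prasad, {\it Reduction of homomorphisms mod $p$ and algebraicity}, J. Number Theory {\bf 105} (2004), 322--332.

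\bibitem[Ko]{Ko} R.~Komiya, {\it On the higher algebraic $K$--groups of arithmetically equivalent number fields}, arXiv:2607.26685.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, K.~Wingberg, {\it Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Pr]{Pr} D.~Prasad, {\it A refined notion of arithmetically equivalent number fields, and curves with isomorphic Jacobians}, Adv. Math. {\bf 312} (2017), 198--208.

\bibitem[Sch]{Sch} P.~Schneider, {\it \"Uber gewisse Galoiscohomologiegruppen}, Math. Z. {\bf 168} (1979), 181--205.

\bibitem[So]{So} C.~Soul\'e, {\it On higher $p$--adic regulators}, in: Algebraic $K$--theory (Evanston, 1980), Lecture Notes in Math. {\bf 854}, Springer, 1981, 372--401.

\bibitem[To]{To} A.~Topaz, {\it Algebraic dependence and Milnor $K$--theory}, arXiv:2211.14665.

\bibitem[We]{We} C.~Weibel, {\it The $K$--book}, Grad. Stud. Math. {\bf 145}, Amer. Math. Soc., 2013.

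\bibitem[Yo]{Yo} T.~Yoshida, {\it On $G$--functors II: Hecke operators and $G$--functors}, J. Math. Soc. Japan {\bf 35} (1983), 179--190.

\end{thebibliography}

\end{document}
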